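\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the maximal scarring for eigenstates of nonlinear Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical measures of a quantized smooth Anosov map of the $2$-torus, which need not be close to a linear map. We prove that if each ergodic component is weighted by its Lyapunov exponent, then the Lebesgue component is at least as heavy as all the components of zero entropy together. In particular, a scar always forces a Lebesgue component. This was known for linear maps, by results of Faure--Nonnenmacher and Brooks. We deduce it from a theorem valid in any dimension, for partially hyperbolic symplectic maps with one-dimensional strong bundles.
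\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a chaotic symplectic map of the torus $\T^2$, quantized by unitary matrices $U_h$. As Planck's constant $h$ tends to zero, the phase space distributions of eigenstates of $U_h$ accumulate on $M$-invariant probability measures, called the semiclassical measures of $M$. An Anosov map has many invariant measures, from the Lebesgue measure to the Dirac measures on its periodic orbits. Most eigenstates converge to the former \cite{BDB,Z}. For the exceptional ones we ask:
\begin{quote}
How much of a semiclassical measure can be localized, and what does a localized part impose on the remainder?
\end{quote}

For linear maps (cat maps) there is a precise answer. After a first bound by Bonechi and De~Bi\`evre \cite{BoDB}, Faure and Nonnenmacher \cite{FN} proved that the pure point and Lebesgue components of a semiclassical measure $\mu$ satisfy
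\begin{equation}\label{e:FN}
\mu_{pp}(\T^2)\le\mu_{\Leb}(\T^2).
\end{equation}
Equality holds for the measures $\frac12(\delta_\gamma+\Leb)$ constructed in \cite{FNDB}, where $\gamma$ is a periodic orbit. Brooks \cite{Br} refined \eqref{e:FN} as follows (see also \cite[\S1.4]{N1}). If $\lambda$ is the Lyapunov exponent and $0<H_0<\lambda/2$, the ergodic components of entropy $<H_0$ weigh no more than those of entropy $>\lambda-H_0$. Schwartz \cite{Sch} showed that $\mu$ has full support. Linear maps in higher dimension are treated in \cite{BoDB,FN,K,R2,DJe}.

For nonlinear systems, the known constraints concern the total entropy or the support; see \cite{N2} for a recent survey. The entropy bounds of \cite{A,AN} were extended to Anosov maps in \cite{N1}. On $\T^2$ they read
\[
H_{KS}(\mu)\ge\int\log J^u\,d\mu-\lambda_{\max}/2,
\]
where $J^u$ is the unstable Jacobian and $\lambda_{\max}$ the maximal expansion rate. For Anosov geodesic flows on surfaces, Rivi\`ere \cite{R1} obtained $H_{KS}(\mu)\ge\frac12\int\log J^u\,d\mu$, and $\mu$ has full support \cite{DJ,DJN}. Such statements cannot detect a Lebesgue component: they all allow a scar of small weight, completed by a fully supported singular measure of large entropy. The extension of \eqref{e:FN} to perturbed cat maps was raised in \cite[\S5.3]{FN}, where the obstacle is identified as the lack of an exact Egorov property up to the Ehrenfest time.

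We obtain this extension, and that of Brooks's theorem, for all smooth Anosov maps. Given an invariant measure $\mu$, denote by $H(x)$ and $\lambda(x)$ the entropy and the positive Lyapunov exponent of the ergodic component through $x$. Let $\lambda_{\Leb}$ be the exponent of the Lebesgue measure.

\begin{thm}\label{t:main}
Let $M$ be a $C^\infty$ symplectic Anosov diffeomorphism of $\T^2$, and let $\mu$ be a semiclassical measure for any quantization of $M$ in the sense of \S\ref{s:qm}. Then
\begin{equation}\label{e:main}
\lambda_{\Leb}\;\mu_{\Leb}(\T^2)\ \ge\ \int_{\{H=0\}}\lambda\,d\mu\ \ge\ \int\lambda\,d\mu_{pp}.
\end{equation}
More generally, for every $d\in[0,1]$,
\begin{equation}\label{e:main2}
\int_{\{H\ge(1-d)\lambda\}}\lambda\,d\mu\ \ge\ \int_{\{H\le d\lambda\}}\lambda\,d\mu .
\end{equation}
\end{thm}

Thus a singular semiclassical measure has no atom, and no component of zero entropy. A periodic orbit $\gamma$ of exponent $\lambda_\gamma$ satisfies
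\[
\mu(\gamma)\le\frac{\lambda_{\Leb}}{\lambda_{\Leb}+\lambda_\gamma},
\]
which is less than $1/2$ when $\gamma$ is more unstable than a typical orbit. For linear $M$ the function $\lambda$ is constant, and we recover the theorems of \cite{FN} and \cite{Br}.

Theorem~\ref{t:main} is the two-dimensional case of Theorem~\ref{t:general}. That theorem holds on any quantized closed symplectic manifold, for partially hyperbolic maps with one-dimensional strong bundles. It bounds the part of $\mu$ which is atomic along the stable leaves by the part which is absolutely continuous along the unstable ones.

From \cite{FN} we take the idea of observing an eigenstate at two instants separated by the Ehrenfest time. From Rivi\`ere \cite{R1} and Gutkin \cite{G} we take the idea of measuring time with the unstable Jacobian. The main new tool is a pair of positive measures which describe the state below the scale $\sqrt h$, one in the unstable and one in the stable direction. They play the role of the anisotropic quantizations of \cite{R2,DZ,DJN}, but require only the Egorov property for a single time step.

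Section~\ref{s:setting} describes the setting. In Section~\ref{s:measures} we construct the two measures and prove two propositions about them. These are combined in Section~\ref{s:weights} to prove the theorems. Section~\ref{s:remarks} discusses sharpness and open cases. Three technical lemmas are proved in the appendices.

\section{Quantized hyperbolic maps}\label{s:setting}

\subsection{Quantum mechanics on a compact phase space}\label{s:qm}
Let $(X,\omega)$ be a closed symplectic manifold with a Riemannian metric, and let $M$ be a $C^\infty$ symplectomorphism of $X$. A \textbf{quantization} of $M$ consists, for a sequence $h\to0$, of finite-dimensional Hilbert spaces $\HH=\HH_h$, linear maps $a\mapsto\hat a=\Op(a)$ from $C^\infty(X)$ to operators on $\HH$, and unitary operators $U=U_h$. We require that $\Op(1)=\mathrm{Id}$, that $\hat a\ge0$ when $a\ge0$, and that
\begin{gather}
\hat a\,\hat b=\Op(ab)+O(h),\qquad [\hat a,\hat b]=\tfrac{ih}{2\pi}\Op(\{a,b\})+O(h^2),\label{e:calc}\\
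U^{-1}\hat a\,U=\Op(a\circ M)+O(h).\label{e:egorov}
\end{gather}
The remainders are in operator norm, uniformly for $a,b$ in bounded subsets of $C^\infty(X)$.

The anti-Wick quantization on $\T^{2n}$ satisfies \eqref{e:calc}. If $M$ is a linear symplectic map composed with a Hamiltonian diffeomorphism, the product of the quantum cat map and the Schr\"odinger propagator satisfies \eqref{e:egorov}; see \cite{BDB} and \cite[\S5]{N1}. Berezin--Toeplitz quantization gives further examples \cite{BMS,Z}.

Throughout, $\psi=\psi_h$ is a sequence of unit vectors such that, for some real $\vartheta_h$,
\begin{equation}\label{e:eigen}
\|U\psi-e^{i\vartheta_h}\psi\|=o(1/|\log h|),\qquad \la\psi,\hat a\psi\ra\to\mu(a)\quad\text{for all }a\in C^\infty(X).
\end{equation}
The limit $\mu$ is an invariant probability measure, which we call a \textbf{semiclassical measure}. Exact eigenstates are of course included.

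\subsection{Partially hyperbolic maps}\label{s:ph}
We assume that there is a continuous invariant splitting $TX=E^s\oplus E^c\oplus E^u$ with $\dim E^s=\dim E^u=1$, and constants $C>0$, $0<\theta<1$, such that at every point and for all $n\ge0$,
\begin{equation}\label{e:dom}
\begin{aligned}
\max\big(1,\|DM^n|_{E^s\oplus E^c}\|\big)&\le C\theta^n\|DM^n|_{E^u}\|,\\
\max\big(1,\|DM^{-n}|_{E^c\oplus E^u}\|\big)&\le C\theta^n\|DM^{-n}|_{E^s}\|.
\end{aligned}
\end{equation}
The center $E^c$ may have any dimension. For an Anosov map of $\T^2$ it is trivial.

The splitting is $\alpha$-H\"older for some $\alpha\in(0,1]$. The bundles $E^u,E^s$ are tangent to invariant continuous foliations with uniformly smooth leaves \cite{BP,HPS}. We choose Borel unit vector fields $e^u,e^s$ in these bundles. We denote by $\phi^u_x,\phi^s_x:\R\to X$ the arclength parametrizations of the leaves through $x$, with initial velocities $e^u_x,e^s_x$.

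Let $J^u=\|DM|_{E^u}\|$. For a fixed large $n_0$, the H\"older function
\[
\tau=\frac1{n_0}\sum_{j<n_0}\log J^u\circ M^j
\]
is positive. Its Birkhoff sums $\tau_n=\sum_{0\le j<n}\tau\circ M^j$ satisfy $e^{\tau_n}\asymp\|DM^n|_{E^u}\|$. A symplectic matrix and its inverse have comparable norms, so
\[
\|DM^{-n}|_{E^s_x}\|\asymp\|DM^n|_{E^u_{M^{-n}x}}\|.
\]
This has two consequences. First, the same function $\tau$ measures the expansion of $M^{-1}$ along $E^s$. Second, by \eqref{e:dom} and the invariance of $\omega$, the bundle $E^c$ is $\omega$-orthogonal to $E^u$ and to $E^s$. Hence $|\omega(e^s,e^u)|$ is bounded below.

Fix a smooth embedding $z=(z_1,\dots,z_m):X\to\R^m$. For each $x$, let $\ell^u_x$ be an affine function of $z$ such that
\[
\ell^u_x(x)=0,\qquad d\ell^u_x(x)\,e^u_x=1,\qquad d\ell^u_x(x)|_{E^s\oplus E^c}=0.
\]
We take its gradient in $\R^m$ tangent to $z(X)$ at $z(x)$, so that these functions form a bounded subset of $C^\infty(X)$. Define $\ell^s_x$ likewise. At $x$, the differentials of $\ell^u_x$ and $\ell^s_x$ are proportional to $\omega(e^s,\cdot)$ and $\omega(e^u,\cdot)$. Therefore
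\begin{equation}\label{e:c}
c(x):=\tfrac1{2\pi}\{\ell^s_x,\ell^u_x\}(x)\quad\text{satisfies}\quad |c(x)|\asymp1 .
\end{equation}

Put $\kappa=\min(1,|\log\theta|/\max\tau)$ and $\beta=\min(\alpha/22,\kappa/10)$. We use two scales below $\sqrt h$ and two above:
\[
\eta=h^{\frac12+2\beta},\qquad\delta=h^{\frac12+\beta},\qquad\sigma=h^{\frac12-3\beta},\qquad\rho=h^{\frac12-4\beta}.
\]
They satisfy
\begin{equation}\label{e:scales}
\frac\eta\delta=\frac\sigma\rho=\frac h{\sigma\eta}=h^\beta,\qquad \rho^2\le\rho^{1+\alpha}\le\frac h\sigma\le\delta,\qquad\frac h\eta\le\rho .
\end{equation}

\subsection{Approximate measurements}
We use von Neumann's model of a measurement with finite precision \cite{vN}. Let $\Gamma_w(t)=(\pi w^2)^{-1/4}e^{-t^2/2w^2}$. For a selfadjoint operator $B$ on a Hilbert space $\mathcal K$, define the isometry
\[
W^w_B:\mathcal K\to L^2(\R;\mathcal K),\qquad (W^w_B\varphi)(t)=\Gamma_w(t-B)\varphi .
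\]
For a bounded Borel function $b$,
\[
(W^w_B)^*\,b(t)\,W^w_B=b^w(B),\qquad\text{where } b^w:=b*\Gamma_w^2 .
\]
Operators are always extended to vector-valued functions of further variables by acting pointwise. Commutators are understood accordingly.

\begin{lem}\label{l:meas}
Let $B,B'$ be selfadjoint on $\mathcal K,\mathcal K'$, with $B$ bounded. Let $Y:\mathcal K\to\mathcal K'$ be bounded, with range in the domain of $B'$. Suppose that $\|(B'Y-YB)e^{ivB}\varphi\|\le P(|v|)$ for all $v\in\R$, where $P$ is a polynomial of degree $\le2$ with nonnegative coefficients. Then
\[
\|(W^w_{B'}Y-YW^w_B)\varphi\|\le Cw^{-1}P(w^{-1}).
\]
The same holds if $\Gamma_w(t)$ is replaced by $(t/w)^j\Gamma_w(t)$, $j=1,2$.
\end{lem}

\begin{proof}
The Fourier transform of $W^w_B\varphi$ in $t$ is $\Gamma_{1/w}(\xi)e^{-i\xi B}\varphi$. By Duhamel's formula,
\[
\|(e^{-i\xi B'}Y-Ye^{-i\xi B})\varphi\|\le|\xi|P(|\xi|).
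\]
We conclude by Plancherel's theorem. For $j=1,2$, the factor $\Gamma_{1/w}(\xi)$ is multiplied by a fixed polynomial in $w\xi$.
\end{proof}

In particular $\|[W^w_B,Y]\|\le Cw^{-1}\|[B,Y]\|$. If $Y$ is selfadjoint, this gives
\begin{equation}\label{e:comm1}
\|[b^w(B),Y]\|\le Cw^{-1}\|b\|_\infty\|[B,Y]\| .
\end{equation}

To locate a state in phase space, we measure the operators $Z_j=\hat z_j$ in succession with precision $\sigma$. This defines an isometry
\[
V=W^\sigma_{Z_m}\cdots W^\sigma_{Z_1}:\HH\to L^2(\R^m_y;\HH),
\]
which satisfies
\begin{equation}\label{e:comm2}
\|[V,Y]\|\le C\sigma^{-1}\max_j\|[Z_j,Y]\| .
\end{equation}
Let $x=x(y)$ be a Borel choice of a point of $X$ minimizing $|y-z(x)|$. Let $\chi(y)$ be the indicator function of $\{|y-z(x)|\le\rho\}$, and put $D_j=Z_j-z_j(x)$.

Consider $\HH$-valued $L^2$ functions $\Phi$ of $y$, and possibly of other variables. We call $\Phi$ \textbf{centered} if, uniformly in $h$,
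\[
\|\Phi\|\le C,\qquad\|D_j\Phi\|\le C\rho,\qquad\|D_iD_j\Phi\|\le Ch/\sigma .
\]
Multiplication by a bounded scalar function preserves this property. In the next lemma, $r$ and $f$ are real functions on $X$ which stay bounded in $C^\infty(X)$. They may depend on $h$, and measurably on the variables of $\Phi$.

\begin{lem}\label{l:loc}
Assume that $r(x)=0$.
\begin{enumerate}
\item[(i)] One has $\|\hat rV\|\le C\sigma$ and $\|(1-\chi)V\|\le Ch^\beta$. The vector $\chi V\psi$ is centered.
\item[(ii)] If $\Phi$ is centered, then $\|\hat r\Phi\|\le C\rho$. If moreover $|dr(x)|\le C\rho^\alpha$, then
\[
\|\hat r\,e^{iv\hat f}\Phi\|\le C\big(h/\sigma+h|v|\rho^\alpha+h^2v^2\big)\qquad(v\in\R).
\]
\end{enumerate}
\end{lem}

The proof is given in Appendix~\ref{a:loc}.

\section{Two measures below the Planck scale}\label{s:measures}

Having found the approximate position $x$ of the state, we measure its unstable coordinate $L^u=\Op(\ell^u_x)$ with the finer precision $\eta$. If the outcome is $t$, we record the point $\phi^u_x(t)$. This defines a probability measure $m^u_\psi$ on $X$:
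\begin{align*}
m^u_\psi(a)&=\iint a(\phi^u_x(t))\,\|(W^\eta_{L^u}V\psi)(y,t)\|^2\,dy\,dt\\
&=\la V\psi,(a\circ\phi^u_x)^\eta(L^u)V\psi\ra .
\end{align*}
We define $m^s_\psi$ in the same way, from $L^s=\Op(\ell^s_x)$ and $\phi^s_x$.

For smooth $a$, Lemma~\ref{l:loc}(i) and \eqref{e:comm2} give
\[
\la\psi,\hat a\psi\ra=\la V\psi,a(x)V\psi\ra+O(\sigma),\qquad\|t\,W^\eta_{L^u}V\psi\|\le\eta+\|L^uV\psi\|\le C\sigma .
\]
So the law of $x$ and the measures $m^u_\psi$, $m^s_\psi$ all converge weakly to $\mu$.

A family $a=a_h$ of Borel functions is called \textbf{$u$-regular} if $\|a\|_\infty=O(|\log h|)$ and the following holds. For every fixed $C_0$, one has $a(p)-a(p')\to0$ uniformly over the pairs $p,p'$ which satisfy, for some $x\in X$,
\begin{equation}\label{e:close}
\dist(p,x)\le C_0\rho,\qquad\dist(p',x)\le C_0\rho,\qquad|\ell^u_x(p)-\ell^u_x(p')|\le C_0\delta .
\end{equation}
Such a function may oscillate at the scale $\sqrt h$ in the unstable direction.

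\begin{pro}\label{p:inv}
If $a$ is $u$-regular, then $m^u_\psi(a\circ M)-m^u_\psi(a)\to0$.
\end{pro}

The corresponding statement for $m^s_\psi$ is the same proposition for $M^{-1}$ and $U^{-1}$.

\begin{proof}
We drop the superscript $u$, and write $\simeq$ for equality up to $o(1)$. Errors of size $h^\beta\|a\|_\infty$ are thus negligible. By \eqref{e:eigen},
\[
|m_{U\psi}(a)-m_\psi(a)|\le2\|a\|_\infty\|U\psi-e^{i\vartheta_h}\psi\|\to0 .
\]
It therefore suffices to prove that $m_{U\psi}(a)\simeq m_\psi(a\circ M)$.

We first express both sides in a single state. The isometry $V'=U^{-1}VU$ is the successive measurement of the operators $Z'_j=U^{-1}Z_jU$. Call its outcome $y'$, and put $x'=x(y')$ and $L'=U^{-1}\Op(\ell_{x'})U$. By \eqref{e:egorov},
\[
Z_j'=\Op(z_j\circ M)+O(h),\qquad L'=\Op(\ell_{x'}\circ M)+O(h).
\]
We have
\begin{align*}
m_\psi(a\circ M)&=\la V\psi,\mathcal BV\psi\ra,&\mathcal B&=(a\circ M\circ\phi_x)^\eta(L),\\
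m_{U\psi}(a)&=\la V'\psi,\mathcal B'V'\psi\ra,&\mathcal B'&=(a\circ\phi_{x'})^\eta(L').
\end{align*}
The operators $Z_j,Z'_j,L,L'$ commute with each other up to $O(h)$. Hence \eqref{e:comm1}, \eqref{e:comm2} and the analogue of \eqref{e:comm2} for $V'$ give
\[
\|[V',\mathcal B]\|+\|[V,\mathcal B']\|\le\frac{Ch}{\sigma\eta}\|a\|_\infty,\qquad\|[V,V']\|\le\frac{Ch}{\sigma^2}.
\]
Setting $\Psi=V'V\psi$, we obtain $m_\psi(a\circ M)\simeq\la\Psi,\mathcal B\Psi\ra$ and $m_{U\psi}(a)\simeq\la\Psi,\mathcal B'\Psi\ra$.

Next we show that $x'$ is close to $Mx$. Lemma~\ref{l:loc}(i) gives
\[
\|(Z'_j-z_j(Mx))V\|\le C\sigma,\qquad\|(Z'_j-z_j(x'))V'\|\le C\sigma,
\]
the second bound after conjugation by $U$. Since $\|[V',Z_j']\|\le Ch/\sigma$, it follows that $\|\dist(Mx,x')\Psi\|\le C\sigma$. Let $\Phi$ be the restriction of $\Psi$ to the set
\[
\Omega=\{(y,y'):\chi(y)=1,\ \dist(Mx,x')\le\rho\}.
\]
Then $\|\Psi-\Phi\|\le Ch^\beta$. Moreover $\Phi$ is centered, because $\chi V\psi$ is centered and $\|[V',Z_j]\|\le Ch/\sigma$. From now on we work on $\Omega$.

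We now compare $L'$ with $L$. Write
\[
\ell_{x'}\circ M=t_0+k\,\ell_x+r,\qquad t_0=\ell_{x'}(Mx),\quad k=d(\ell_{x'}\circ M)(x)\,e^u_x .
\]
Here $t_0=O(\rho)$, $k=O(1)$, $r(x)=0$ and $dr(x)e^u_x=0$. The bundle $E^s\oplus E^c$ is invariant and H\"older, so $|dr(x)|\le C\rho^\alpha$. Apply Lemma~\ref{l:meas} with $Y=\mathrm{Id}$, $B=kL+t_0$ and $B'=L'=B+\hat r+O(h)$. By Lemma~\ref{l:loc}(ii) and \eqref{e:scales},
\[
\|(W^\eta_{L'}-W^\eta_{kL+t_0})\Phi\|\le\frac C\eta\Big(\frac h\sigma+\frac{h\rho^\alpha}\eta+\frac{h^2}{\eta^2}\Big)\le Ch^\beta .
\]
Consequently $\la\Phi,\mathcal B'\Phi\ra\simeq\la\Phi,(a\circ\phi_{x'})^\eta(kL+t_0)\Phi\ra$.

It remains to compare two functions of the same operator $L$. For $|t|\le\rho$ and $|t_1|,|t_2|\le\delta$, consider the points
\[
p=M\phi_x(t+t_1),\qquad p'=\phi_{x'}(kt+t_0+t_2).
\]
Both lie within $C\rho$ of $x'$, and at both of them $\ell_{x'}$ equals $kt+t_0+O(\delta+\rho^2)$. So they satisfy \eqref{e:close}. The density $\Gamma_\eta^2$ has mass $O(h^\infty)$ outside $[-\delta,\delta]$. By $u$-regularity, we get uniformly for $|t|\le\rho$
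\[
(a\circ M\circ\phi_x)^\eta(t)\simeq(a\circ\phi_{x'})^\eta(kt+t_0).
\]
Finally $\|\one_{|L|>\rho}\Phi\|\le\|L\Psi\|/\rho\le Ch^\beta$. Hence $\la\Phi,\mathcal B\Phi\ra\simeq\la\Phi,\mathcal B'\Phi\ra$.
\end{proof}

The second proposition says that $m^s_\psi$ and $m^u_\psi$ obey the constraints on the position and momentum distributions of a particle on the line. We write $D_t=-i\partial_t$.

\begin{pro}\label{p:unc}
For any Borel functions $F,G:X\to[0,1]$, possibly depending on $h$,
\[
m^s_\psi(\tau F)+m^u_\psi(\tau G)\le\mu(\tau)\,\sup_{x\in X}\big\|F(\phi^s_x(t))+(G\circ\phi^u_x)^\eta(hc(x)D_t)\big\|+o(1),
\]
where the norm is that of operators on $L^2(\R_t)$.
\end{pro}

\begin{proof}
Write $K=L^s$, $L=L^u$, $F_x=F\circ\phi^s_x$ and $G_x=G\circ\phi^u_x$. The vector $\Phi=\tau(x)^{1/2}\chi V\psi$ is centered, and $\|\Phi\|^2\to\mu(\tau)$. The outcomes $t$ in the definition of $m^s_\psi$ and $m^u_\psi$ are $O(\sigma)$ in mean square, and $\tau$ is continuous. So the left side equals
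\[
\la\Phi,F_x^\eta(K)\Phi\ra+\la\Phi,G_x^\eta(L)\Phi\ra+o(1).
\]
With $W=W^\eta_K$, the first term is exactly $\la W\Phi,F_x(t)W\Phi\ra$.

To treat the second term, introduce the operator $\tilde L=L+hc(x)D_t$ on $\HH$-valued functions of $(y,t)$. By \eqref{e:calc} and \eqref{e:c},
\[
[K,L]=ihc(x)+\mathcal R,\qquad\mathcal R=\tfrac{ih}{2\pi}\hat r+O(h^2),\quad r(x)=0 .
\]
Differentiating $e^{i\xi K}Le^{-i\xi K}$ in $\xi$, we find
\[
(L+hc(x)\xi)\,e^{-i\xi K}-e^{-i\xi K}L=i\,e^{-i\xi K}\int_0^\xi e^{iv'K}\,\mathcal R\,e^{-iv'K}\,dv' .
\]
After multiplication by $\Gamma_{1/\eta}(\xi)$, the left side is the Fourier transform of $\tilde LW-WL$. Commuting $\hat r$ through the exponentials and using Lemma~\ref{l:loc}(ii) gives
\[
\|\mathcal R\,e^{-iv'K}e^{ivL}\Phi\|\le Ch(\rho+h|v'|+h|v|).
\]
Since $h/\eta\le\rho$, we deduce that
\[
\|(\tilde LW-WL)e^{ivL}\Phi\|\le Ch\eta^{-1}(\rho+h|v|).
\]
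Lemma~\ref{l:meas} with $Y=W$ now yields
\[
\|(W^\eta_{\tilde L}W-WW^\eta_L)\Phi\|\le Ch\rho/\eta^2=Ch^{\frac12-8\beta}\to0 .
\]
Therefore $\la\Phi,G_x^\eta(L)\Phi\ra=\la W\Phi,G_x^\eta(\tilde L)W\Phi\ra+o(1)$.

It remains to bound the norm of $F_x(t)+G_x^\eta(\tilde L)$. Fix $y$ and an eigenspace of $L$, with eigenvalue $\varsigma$. There the operator acts as $F_x(t)+G^\eta_x(\varsigma+hc(x)D_t)$. Conjugation by $e^{-i\varsigma t/(hc(x))}$ removes $\varsigma$, and the proposition follows.
\end{proof}

\section{Weights of the components of a semiclassical measure}\label{s:weights}

Cover $X$ by finitely many open foliation boxes for the unstable foliation. In each box, disintegrate $\mu$ into probability measures $\mu^u_x$ on the plaques. Let $B^u(x,r)$ be the arc of radius $r$ around $x$ in its plaque. For $\mu$-almost every $x$, the ratio $\mu^u_x(B^u(x,r))/r$ has a limit in $(0,\infty]$ as $r\to0$, which is finite exactly on the absolutely continuous part of $\mu^u_x$. We set
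\begin{gather*}
\mathcal P^u=\{x:\mu^u_x(\{x\})>0\},\qquad\mathcal A^u=\Big\{x:\lim_{r\to0}\frac{\mu^u_x(B^u(x,r))}r<\infty\Big\},\\
\dim^u(x)=\limsup_{r\to0}\frac{\log\mu^u_x(B^u(x,r))}{\log r}.
\end{gather*}
Modulo $\mu$-null sets, these objects are $M$-invariant and independent of the boxes. We define $\mathcal P^s$, $\mathcal A^s$ and $\dim^s$ likewise.

The atoms of $\mu$ belong to $\mathcal P^s$. The restriction of $\mu$ to $\mathcal A^u$ is invariant and absolutely continuous along the unstable leaves. It is thus a multiple of a Gibbs $u$-state in the sense of Pesin and Sinai \cite{PS}. Our general result is the following.

\begin{thm}\label{t:general}
Let $M$ be a quantized symplectomorphism satisfying the assumptions of \S\ref{s:ph}, and let $\mu$ be a semiclassical measure. Then
\begin{equation}\label{e:gen1}
\int_{\mathcal P^s}\log J^u\,d\mu\le\int_{\mathcal A^u}\log J^u\,d\mu,
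\end{equation}
and for every $d\in[0,1]$,
\begin{equation}\label{e:gen2}
\int_{\{\dim^s\le d\}}\log J^u\,d\mu\le\int_{\{\dim^u\ge1-d\}}\log J^u\,d\mu .
\end{equation}
Both inequalities remain true if $s$ and $u$ are exchanged in the domains of integration.
\end{thm}

\begin{proof}
The proof has two parts. In the first, we transport one compact set backward and another forward by half of the local Ehrenfest time. They become sets of positions and of momenta at the scale $\sqrt h$, and the uncertainty principle bounds the sum of their masses. In the second part, we choose the two sets according to the conditional measures of $\mu$.

\subsection*{First part: a covering inequality}
For a compact set $Y\subset X$ and $0<\eps<1$, let $N^u(Y,\eps)$ be the least integer $N$ such that, for every $x$, the set $\{t\in[-1,1]:\phi^u_x(t)\in Y\}$ can be covered by $N$ open intervals of length $\eps$. Define $N^s$ likewise. We claim that for all compact sets $Y,Y'$,
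\begin{equation}\label{e:cover}
\int_Y\tau\,d\mu+\int_{Y'}\tau\,d\mu\le\mu(\tau)\Big(1+C\sqrt{\eps\,N^u(Y,\eps)\,N^s(Y',\eps)}\Big),
\end{equation}
where $C$ does not depend on $Y$, $Y'$ or $\eps$.

Fix $Y,Y',\eps$. The covering intervals are open, the foliation is continuous and $X$ is compact. So a small closed neighbourhood of $Y$ has the same covering number as $Y$. We can therefore choose a smooth $g$ with $\one_Y\le g\le1$ and $N^u(\supp g,\eps)=N^u(Y,\eps)$.

Let $T=\frac12\log(\eps/h)$. We observe $g$ along the orbit of $p$, using $\tau$ as a clock:
\[
g(p,t):=g(M^np)\qquad\text{for }\tau_n(p)\le t<\tau_{n+1}(p).
\]
Define
\[
S(p)=\int_0^Tg(p,t)\,dt,\qquad G(p)=\frac1{\tau(p)}\int_T^{T+\tau(p)}g(p,t)\,dt\in[0,1].
\]
Since $g(p,t+\tau(p))=g(Mp,t)$, we have the exact identity
\begin{equation}\label{e:cob}
\tau G=\tau g+S\circ M-S .
\end{equation}
The following facts about the classical dynamics are proved in Appendix~\ref{a:class}.

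\begin{lem}\label{l:class}
(i) The family $S$ is $u$-regular.

(ii) Let $h$ be small, $x\in X$, and let $I$ be an interval of length $\sqrt{h/\eps}$. Then the set $\{t\in I:G(\phi^u_x(t))\ne0\}$ can be covered by $CN^u(Y,\eps)$ intervals of length $\sqrt{h\eps}$, with $C$ independent of $Y$ and $\eps$.
\end{lem}

By \eqref{e:cob}, part (i) and Proposition~\ref{p:inv},
\[
\lim_{h\to0}m^u_\psi(\tau G)=\mu(\tau g)\ge\int_Y\tau\,d\mu .
\]
The same construction for $M^{-1}$ and $Y'$, with the same clock $\tau$, gives a function $F:X\to[0,1]$ with $\lim m^s_\psi(\tau F)\ge\int_{Y'}\tau\,d\mu$. It satisfies (ii) along the stable leaves.

We now estimate the norm in Proposition~\ref{p:unc}. Fix $x$ and set
\begin{align*}
\mathcal E_1&=h^{-1/2}\,\{t:F(\phi^s_x(t))\ne0\},\\
\mathcal E_2&=c(x)^{-1}h^{-1/2}\,\big(\{t:G(\phi^u_x(t))\neq0\}+[-\delta,\delta]\big).
\end{align*}
After the change of variable $t\mapsto\sqrt h\,t$, the operator in question is nonnegative and at most $\one_{\mathcal E_1}(t)+\one_{\mathcal E_2}(D_t)+O(h^\infty)$. The sum of two orthogonal projections has norm at most $1$ plus the norm of their product. For the product we use the next lemma, proved in Appendix~\ref{a:unc}. It is an elementary variant of the uncertainty principles of \cite{DS,SVW}.

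\begin{lem}\label{l:unc}
Let $R\ge1$ and let $\mathcal E_1,\mathcal E_2\subset\R$ be Borel sets. Suppose that the intersection of $\mathcal E_j$ with any interval of length $R$ can be covered by $N_j$ intervals of length $1/R$. Then, with an absolute constant $C$,
\[
\|\one_{\mathcal E_1}(t)\one_{\mathcal E_2}(D_t)\|^2\le CN_1N_2/R^2 .
\]
\end{lem}

For small $h$ we have $\delta\le\sqrt{h\eps}$. By Lemma~\ref{l:class}(ii) and \eqref{e:c}, Lemma~\ref{l:unc} applies uniformly in $x$, with
\[
R=\eps^{-1/2},\qquad N_1\le CN^s(Y',\eps),\qquad N_2\le CN^u(Y,\eps).
\]
Letting $h\to0$ in Proposition~\ref{p:unc} proves \eqref{e:cover}.

\subsection*{Second part: choosing the sets}
Let $A$ be a Borel set and $b>0$. Suppose that
\begin{equation}\label{e:dens}
r^{-b}\mu^u_x(B^u(x,r))\to\infty\quad\text{as }r\to0,\qquad\text{for almost every }x\in A .
\end{equation}
There are compact sets $Y\subset A$, with $\mu(A\setminus Y)$ arbitrarily small, on which this divergence is uniform in each box. In any plaque, points of $Y$ at mutual distances $\ge\eps/2$ are the centers of disjoint arcs of radius $\eps/4$. The conditional measure of the plaque has mass $1$, so there are $o(\eps^{-b})$ such points, uniformly over the plaques. An unstable segment of length $2$ is covered by a bounded number of plaques. Hence
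\[
N^u(Y,\eps)=o(\eps^{-b})\qquad\text{as }\eps\to0 .
\]
The same holds for the stable foliation. Similarly, $\mathcal P^s$ is exhausted in measure by compact sets $Y'$ on which $\mu^s_x(\{x\})$ is bounded below. For those, $N^s(Y',\eps)=O(1)$.

To prove \eqref{e:gen1}, take $A=X\setminus\mathcal A^u$, which satisfies \eqref{e:dens} with $b=1$, and $A'=\mathcal P^s$. For $Y\subset A$ and $Y'\subset A'$ as above, $\eps N^u(Y,\eps)N^s(Y',\eps)\to0$. Let $\eps\to0$ in \eqref{e:cover}, and then let $Y,Y'$ exhaust $A,A'$. We obtain
\begin{equation}\label{e:final}
\int_{A'}\tau\,d\mu\le\int_{X\setminus A}\tau\,d\mu .
\end{equation}
On invariant sets, $\tau$ and $\log J^u$ have the same integral. This gives \eqref{e:gen1}.

To prove \eqref{e:gen2}, we may assume $d<1$. Let $0\le d'<1-d$, and take $A=\{\dim^u\le d'\}$ and $A'=\{\dim^s\le d\}$. Choose $b$ with $d'<b<1-d$. Then $A$ satisfies \eqref{e:dens}, and $A'$ satisfies its stable analogue with exponent $1-b$. So \eqref{e:final} holds again. Letting $d'\nearrow1-d$ gives \eqref{e:gen2}.

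The last assertion follows by exchanging the roles of the two foliations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We use two classical facts about an ergodic measure of a smooth symplectic Anosov map of $\T^2$, with entropy $H$ and exponents $\pm\lambda$. Its conditional measures on stable leaves, and on unstable leaves, have pointwise dimension $H/\lambda$ almost everywhere \cite{Y,LY}. Moreover $H\le\lambda$, with equality only for the Lebesgue measure \cite[Ch.~4]{Bo}.

Forward Birkhoff averages of continuous functions are constant on stable leaves, and backward averages on unstable leaves. So $\mu$ has the same conditional measures as its ergodic components, and $\dim^s=\dim^u=H/\lambda$ almost everywhere. On invariant sets, $\log J^u$ and $\lambda$ have the same integral. Thus \eqref{e:gen2} is \eqref{e:main2}.

The restriction of $\mu$ to $\{H=\lambda\}$ is $\mu_{\Leb}$, so the case $d=0$ is the first inequality in \eqref{e:main}. The second holds because atoms lie on periodic orbits, which have zero entropy.
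\end{proof}

\section{Remarks and comments}\label{s:remarks}

\subsection{On the sharpness of the inequalities}
The states of \cite{FNDB} give equality in \eqref{e:main}, so no constant can be gained in the class of maps considered. We do not know whether equality, with positive sides, can occur for a map which is not smoothly conjugate to a linear one.

In higher dimension, the Gibbs $u$-state in \eqref{e:gen1} cannot be replaced by the Lebesgue measure. Let $B\in SL(3,\Z)$ have characteristic polynomial $t^3-t-1$, and let $M=\operatorname{diag}(B,{}^tB^{-1})$ act on $\T^3_q\times\T^3_p$. The eigenvalue of largest modulus is the real root, and it is simple, so \eqref{e:dom} holds. The quantum map permutes the position basis and fixes the constant function. The corresponding semiclassical measure is the Haar measure of $\{p=0\}$, a scar of the type found by Kelmer \cite{K}. It is singular, and both $\mathcal P^s$ and $\mathcal A^u$ have full measure. So \eqref{e:gen1} is again an equality.

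\subsection{About the entropy}
Consider the function $H/\lambda$ as a random variable for the probability measure $\lambda\mu/\mu(\lambda)$. By \eqref{e:main2} it stochastically dominates $1-H/\lambda$, so its mean is at least $1/2$. This is the bound $H_{KS}(\mu)\ge\frac12\int\log J^u\,d\mu$, the analogue for maps of the theorem of \cite{R1}. Inequality \eqref{e:main2} constrains the whole distribution of $H/\lambda$, and it is the endpoint $d=0$ that produces a Lebesgue component.

\subsection{About the Ehrenfest time}
The sets $Y'$ and $Y$ are observed at instants between which the total expansion is of order $e^{2T}=\eps/h$. The number of iterations needed for this depends on the orbit, which is the origin of the Lyapunov weights. Identity \eqref{e:cob} collects all these iterations into the single function $S$, of size $O(|\log h|)$. For this reason one time step of Egorov's property suffices, and quasimodes as in \eqref{e:eigen} are allowed.

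\subsection{Higher-dimensional strong bundles?}
The assumption $\dim E^u=1$ makes the expansion an additive cocycle, and reduces the Planck-scale problem to one degree of freedom. Both features are essential to our argument. It does not apply to Anosov maps in higher dimension whose fastest direction is not separated from the others.

\appendix

\section{Proof of Lemma~\ref{l:loc}}\label{a:loc}

Let $V_j$ be defined like $V$, with $\Gamma_\sigma(t)$ replaced by $(t/\sigma)\Gamma_\sigma(t)$ in the $j$-th factor. Its norm is bounded. By Lemma~\ref{l:meas}, each $Z_i$ commutes with each factor of $V$ or $V_j$ up to $O(h/\sigma)$. Moving $y_i-Z_i$ next to the $i$-th factor, we get
\begin{equation}\label{e:Vj}
(y_j-Z_j)V=\sigma V_j+O(h/\sigma),\qquad\|(y_i-Z_i)V_j\|\le C\sigma .
\end{equation}
By \eqref{e:calc} and the positivity of $\Op$, we have uniformly in $y$
\[
\sum_j(y_j-Z_j)^2\ge\Op(|y-z|^2)-Ch\ge|y-z(x)|^2-Ch .
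\]
Together with \eqref{e:Vj}, this gives $\big\||y-z(x)|\,V\big\|\le C\sigma$. Hence $\|D_jV\|\le C\sigma$ and $\|(1-\chi)V\|\le C\sigma/\rho$. Since $D_i$ is bounded, we also have
\[
\chi D_iD_jV=-\sigma\chi D_iV_j+(y_j-z_j(x))\,\chi D_iV+O(h/\sigma).
\]
Here $\|\chi D_iV_j\|\le C\rho$ by \eqref{e:Vj}. The right side is therefore $O(\sigma\rho+h/\sigma)=O(h/\sigma)$, and $\chi V\psi$ is centered.

Extend $r$ to $\R^m$ using a tubular neighbourhood of $z(X)$, and apply Taylor's formula at $z(x)$. By \eqref{e:calc},
\[
\hat r=\sum_jc_jD_j+\sum_{i,j}\hat b_{ij}D_iD_j+O(h),
\]
where $|c_j|\le C|dr(x)|$ and the $b_{ij}$ are bounded in $C^\infty(X)$. As the $D_i$ are bounded, this proves $\|\hat rV\|\le C\sigma$ and $\|\hat r\Phi\|\le C\rho$. If $|dr(x)|\le C\rho^\alpha$, it also gives
\[
\|\hat r\Phi\|\le C(\rho^{1+\alpha}+h/\sigma)\le Ch/\sigma .
\]

For the last estimate, write $\{r,f\}=\{r,f\}(x)+r_1$. The constant term is $O(\rho^\alpha)$, and $r_1(x)=0$. Since $\|[\hat r_1,e^{iv\hat f}]\|\le Ch|v|$, we have $\|\hat r_1e^{iv\hat f}\Phi\|\le C(\rho+h|v|)$. By \eqref{e:calc},
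\[
\|[\hat r,\hat f]e^{iv\hat f}\Phi\|\le Ch(\rho^\alpha+h|v|).
\]
Duhamel's formula then gives $\|[\hat r,e^{iv\hat f}]\Phi\|\le C(h|v|\rho^\alpha+h^2v^2)$, which completes the proof.\qed

\section{Proof of Lemma~\ref{l:class}}\label{a:class}

(i) Clearly $0\le S\le T=O(|\log h|)$. Let $p,p'$ satisfy \eqref{e:close}, and let $(p_v)_{v\in[0,1]}$ be the minimizing geodesic from $p$ to $p'$. Its velocity is $O(\rho)$. The function $v\mapsto\ell^u_x(p_v)$ has total increment $O(\delta)$ and second derivative $O(\rho^2)$, so its first derivative is $O(\delta)$. By H\"older continuity of the splitting, the $E^u$-component of $\dot p_v$ is $O(\delta+\rho^{1+\alpha})=O(\delta)$. Using \eqref{e:dom} and $\theta^n\le e^{-\kappa\tau_n}$, we find
\begin{equation}\label{e:stretch}
|DM^n\dot p_v|\le C\big(e^{\tau_n(p_v)}\delta+e^{(1-\kappa)\tau_n(p_v)}\rho\big).
\end{equation}

Let $n_1=O(|\log h|)$ be the first integer with $\tau_{n_1}(p)\ge T+1$. We claim that, for small $h$,
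\[
|\tau_n(p_v)-\tau_n(p)|\le1\qquad\text{for all }n\le n_1\text{ and all }v .
\]
If the claim holds for a given $n$, then $e^{\tau_n(p_v)}\le Ch^{-1/2}$. So \eqref{e:stretch} is at most $C(h^\beta+h^{\kappa/2-4\beta})\le C_1h^\beta$, with $C_1$ independent of $n$. If it holds for all $j<n$, the H\"older continuity of $\tau$ therefore gives
\[
|\tau_n(p_v)-\tau_n(p)|\le Cn_1h^{\alpha\beta}\le1 .
\]
The claim follows by induction.

Thus, for $n\le n_1$, we have $\dist(M^np,M^np')\le C_1h^\beta$ and $|\tau_n(p)-\tau_n(p')|\le Cn_1h^{\alpha\beta}$. At both $p$ and $p'$,
\[
S=\sum_{n<n_1}(g\circ M^n)\,\big(\min(\tau_{n+1},T)-\min(\tau_n,T)\big).
\]
Hence $|S(p)-S(p')|\le Cn_1^2h^{\alpha\beta}\to0$.

(ii) The segment $J=\phi^u_x(I)$ has length $e^{-T}$. Let $n_2$ be the first integer such that $M^{n_2}J$ has length $\ge1$. This length is bounded, and the lengths of $M^jJ$ for $j\le n_2$ are $O(\theta^{n_2-j})$. Since $\tau$ is H\"older, $\tau_{n_2}$ has bounded oscillation on $J$. Comparing lengths gives $|\tau_{n_2}-T|\le C$ on $J$.

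If $p\in J$ and $G(p)\ne0$, then $M^np\in\supp g$ for some $n$ with $|\tau_n(p)-T|\le\max\tau$. This forces $|n-n_2|\le C$. For each of these boundedly many $n$, the map $M^n$ sends $J$ onto a segment of bounded length, with derivative $\asymp e^T$. On that segment $\supp g$ is covered by $CN^u(Y,\eps)$ arcs of length $\eps$. Their preimages have length at most $C\eps e^{-T}=C\sqrt{h\eps}$. All constants here depend only on $M$, $\tau$ and the metric.\qed

\section{Proof of Lemma~\ref{l:unc}}\label{a:unc}

We denote the Fourier transform by $\mathcal F$. Fix a Schwartz function $\zeta\ge\one_{[-1,1]}$ with $\mathcal F\zeta$ supported in $[-1,1]$. Let $b$ be the convolution of $R\zeta(R\,\cdot)$ with the indicator function of $\mathcal E_2+[-1/R,1/R]$. Then:
\begin{itemize}
\item $b$ is bounded and $b\ge\one_{\mathcal E_2}$;
\item $\int_Ib\le CN_2/R$ for every interval $I$ of length $R$;
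\item $\mathcal Fb$ is supported in $[-R,R]$, so $\la\varphi,b(D_t)\varphi'\ra=0$ when the supports of $\varphi$ and $\varphi'$ are at distance $>R$.
\end{itemize}

Let $\varphi\in L^2(\R)$ vanish outside $\mathcal E_1$. Cut $\R$ into intervals of length $R$. In each of them, split $\varphi$ into at most $N_1$ disjointly supported pieces, each carried by an interval of length $1/R$. Call all these pieces $\varphi_j$. For each $j$, there are at most $5N_1$ indices $i$ with $\la\varphi_i,b(D_t)\varphi_j\ra\ne0$. Since $b(D_t)\ge0$, the Cauchy--Schwarz inequality gives
\[
\|\one_{\mathcal E_2}(D_t)\varphi\|^2\le\la\varphi,b(D_t)\varphi\ra\le5N_1\sum_j\la\varphi_j,b(D_t)\varphi_j\ra .
\]

Fix $\zeta_1\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and put $k_R=R^{-1}|\mathcal F\zeta_1|(\cdot/R)$. For a suitable $t_j$ we have $\varphi_j(t)=\zeta_1(R(t-t_j))\varphi_j(t)$. By Cauchy--Schwarz again, $|\mathcal F\varphi_j|^2\le C\,k_R*|\mathcal F\varphi_j|^2$. Therefore
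\[
\la\varphi_j,b(D_t)\varphi_j\ra\le C\|\varphi_j\|^2\sup_\xi\int b(\xi')\,k_R(\xi'-\xi)\,d\xi'\le CN_2R^{-2}\|\varphi_j\|^2 .
\]
Summing over $j$ proves the lemma.\qed

\end{document}
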